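\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref,titlesec}
\titleformat{\section}{\large\bf}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\bf}{\thesubsection}{1em}{}[.]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W_\ell}
\newcommand{\Wb}{\overline{\mathbb W}_\ell}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\title{\bf\large Long-time limits and all stationary measures\\ of non-intersecting directed polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

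\begin{abstract}
We study $\ell$ non-intersecting continuous directed polymers of length $t$ in a white noise environment, arriving from directions $a_1\le\dots\le a_\ell$, some of which may coincide. We prove that ratios of their partition functions converge almost surely, and that the limit is the partition function of $\ell$ non-intersecting semi-discrete polymers driven by Brownian motions with drifts $a_i$. The approximation holds on windows of size $o(t^{2/3})$, with a stretched exponential error, and this scale is optimal. We then show that these limits are the only extremal stationary measures. This proves the full-space conjectures of Barraquand and Le Doussal. More generally, every limit law of the recentred solution, from any initial data, is a mixture of these measures. We also classify the stationary measures of the O'Connell--Warren multilayer stochastic heat equation: the extremal ones are independent Brownian motions with arbitrary drifts, in any order.
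\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\subsection*{Motivation}
Directed lines that share a random potential and cannot cross are a basic model for planar vortex arrays \cite{Kar}. For a single line the long-time picture is understood. Ratios of partition functions converge to the exponential of a Brownian motion, in law \cite{DZ} and almost surely \cite{JRS}. The joint law of the limits in different directions is explicit \cite{GRSS}. There is no other extremal stationary measure \cite{JRS,DS}.

For several lines, Barraquand and Le Doussal \cite{BLD} found an explicit stationary state and argued that it describes very long polymers. They left open whether it does so in all directions, up to which distance, and whether other stationary states exist. This paper answers these three questions.

\section{Model and main results}

\subsection{Non-intersecting directed polymers}
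Let $\eta$ be a space-time white noise. Let $Z(x,s|y,t)$ solve $\partial_tZ=\frac12\partial_{yy}Z+\eta Z$ with initial data $\delta_x$ at time $s$. Put $\W=\{\vec y\in\R^\ell:y_1<\dots<y_\ell\}$, with closure $\Wb$. For $\vec x,\vec y\in\W$, the partition function of $\ell$ non-intersecting polymers is
\[
Z_\ell(\vec x,s|\vec y,t)=\det\big(Z(x_i,s|y_j,t)\big)_{i,j=1}^\ell ,
\qquad\text{and we write}\qquad K_t(\vec x,\vec y)=Z_\ell(\vec x,-t|\vec y,0).
\]
It is the Green's function of the equation
\begin{equation}\label{eq:spde}
\partial_tU=\frac12\sum_i\partial_{y_iy_i}U+U\sum_i\eta(y_i,t)\quad\text{in }\W,\qquad U=0\text{ on }\partial\W .
\end{equation}
The symbols $\le,\vee,\wedge$ act coordinatewise and $|\cdot|$ is the maximum norm. We normalize functions at the point $\vec o=(1,2,\dots,\ell)$. To compare positive functions up to a constant factor we use
\[
d_R(F,G)=\sup_{\vec y,\vec z\in\W\cap[-R,R]^\ell}\log\frac{F(\vec y)\,G(\vec z)}{F(\vec z)\,G(\vec y)} .
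\]
The supremum includes points arbitrarily close to the walls of $\W$.

\subsection{The stationary model}
Let $GT(\vec y)$ be the set of arrays $(z_i^k)_{1\le i\le k\le\ell}$ with $z^\ell=\vec y$ and $z_i^{k+1}\le z_i^k\le z_{i+1}^{k+1}$. For continuous functions $f=(f_1,\dots,f_\ell)$ on $\R$, set
\begin{equation}\label{eq:Zf}
Z^{f}(\vec y)=\int_{GT(\vec y)}\exp\sum_{k=1}^\ell\Big(\sum_{i=1}^kf_{\ell-k+1}(z_i^k)-\sum_{i=1}^{k-1}f_{\ell-k+1}(z_i^{k-1})\Big)\prod_{i\le k<\ell}dz_i^k .
\end{equation}
All Brownian motions below are two-sided and vanish at $0$. If $B_1,\dots,B_\ell$ are independent Brownian motions with drifts $\vec a\in\Wb$, then $Z^B$ is the function $Z^{\rm stat}_\ell(\,\cdot\,;\vec a)$ of \cite{BLD}. We write $\mu_{\vec a}$ for the law of $Z^B/Z^B(\vec o)$.

The main result of \cite{BLD} is that, for fixed $\vec x$, the ratios $K_t(\vec x,\vec y)/K_t(\vec x,\vec z)$ tend to those of $\mu_{\vec 0}$. There, stationarity is derived from the log-gamma polymer, while the convergence rests on a physical argument. Dauvergne and Syed \cite[Section 3]{DSy} have since shown that the recentred KPZ line ensemble converges in law to independent Brownian motions. This covers, in law, polymers that all start from one point. Three further statements are conjectured in \cite{BLD}:
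\begin{enumerate}
\item[(a)] for $\vec x=\vec at$ with any $\vec a\in\Wb$, the limit is $\mu_{\vec a}$;
\item[(b)] the approximation remains valid at distances $o(t^{2/3})$;
\item[(c)] the $\mu_{\vec a}$ are all the extremal stationary measures of \eqref{eq:spde}.
\end{enumerate}

\subsection{Main results}
Our first theorem proves (a), with almost sure convergence.

\begin{theorem}\label{thm:conv}
For each $\vec a\in\Wb$ there is a random function $\Phi^{\vec a}$ of law $\mu_{\vec a}$, determined by $\eta$, with the following property. Almost surely, for every $R$ and every family $\vec x_t\in\W$ with $\vec x_t/t\to\vec a$,
\[
\lim_{t\to\infty}d_R\big(K_t(\vec x_t,\cdot),\Phi^{\vec a}\big)=0 .
\]
\end{theorem}

When the $a_i$ are distinct, pointwise convergence follows quickly from \cite{JRS,GRSS}, since the limit is a determinant of one-polymer limits. That determinant vanishes when two directions coincide, as they do for fixed $\vec x$. The main content of Theorem \ref{thm:conv} lies in this case. The next theorem proves (b), with a rate.

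\begin{theorem}\label{thm:scale}
For each $\vec a\in\Wb$ there is a constant $C$ such that, whenever $1\le R\le t^{2/3}$,
\[
\PP\Big(\sup_{\vec x\in\W:\ |\vec x-\vec at|\le t^{2/3}}d_R\big(K_t(\vec x,\cdot),\Phi^{\vec a}\big)>e^{-\sqrt R}\Big)\le C\Big(\frac R{t^{2/3}}\Big)^{3/8}.
\]
\end{theorem}

For example, with $R=o(t^{2/3})$ the relative error on the whole window is $O(e^{-\sqrt R})$ with probability tending to one. The scale $t^{2/3}$ cannot be improved, see Remark \ref{rem:sharp}.

\begin{definition}
Let $F$ be a random positive continuous function on $\W$ with $F(\vec o)=1$, independent of $\eta$. Set $U_t(\vec y)=\int_{\W}F(\vec x)K_t(\vec x,\vec y)\,d\vec x$. The law of $F$ is \emph{stationary} if, for all $t>0$, each $U_t(\vec y)$ is almost surely finite and $U_t/U_t(\vec o)$ has the same finite-dimensional distributions as $F$.
\end{definition}

No translation invariance, moment bound or asymptotic slope is assumed. The following theorem proves (c).

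\begin{theorem}\label{thm:class}
The stationary laws are exactly the mixtures $\int\mu_{\vec a}\,m(d\vec a)$, where $m$ is a probability measure on $\Wb$. The mixture determines $m$. In particular, the extremal stationary laws are exactly the $\mu_{\vec a}$.
\end{theorem}

We deduce it from a description of all possible long-time limits.

\begin{theorem}\label{thm:limits}
Let $t_n\to\infty$. Let $F_n$ be random non-zero $\sigma$-finite measures on $\W$, independent of $\eta$, and set $U_n(\vec y)=\int F_n(d\vec x)K_{t_n}(\vec x,\vec y)$. Assume that each $U_n(\vec y)$ is almost surely finite, and that $U_n(\vec y)/U_n(\vec z)$ is tight in $n$ for all $\vec y,\vec z\in\W$. Let $m_n$ be the disorder-averaged law of $\vec x/t_n$ under $F_n(d\vec x)K_{t_n}(\vec x,\vec o)/U_n(\vec o)$.

Then $(m_n)$ is tight. Along any subsequence for which $m_n\to m$, the finite-dimensional distributions of $U_n/U_n(\vec o)$ converge to those of $\int\mu_{\vec a}\,m(d\vec a)$.
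\end{theorem}

For $\ell=1$, Theorem \ref{thm:class} is due to Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} together with Dunlap and Sorensen \cite{DS}. The latter exclude V-shaped stationary profiles through a fluctuation theorem for shocks, and describe the limits of time-averaged laws started from such profiles. We do not use their result, and Theorem \ref{thm:limits} needs no time average.

\subsection{Outline}
The rest of this section gives some consequences and describes the method. Section \ref{sec:stat} constructs $\Phi^{\vec a}$. Section \ref{sec:long} proves Theorems \ref{thm:conv} and \ref{thm:scale}. Section \ref{sec:class} proves the classification results. The Appendix proves the determinant inequalities that we need. The half-space conjecture of \cite{BLD} is not treated here.

\subsection{Generalizations and applications}
Let $\Delta(\vec y)=\prod_{i<j}(y_j-y_i)$. As all $y_i$ tend to $y$,
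\begin{equation}\label{eq:diag}
Z^{f_1,\dots,f_k}(\vec y)/\Delta(\vec y)\longrightarrow e^{f_1(y)+\dots+f_k(y)}\Big/\prod_{j<k}j!\,.
\end{equation}
So an $\ell$-tuple $f$ of continuous functions vanishing at $0$ is determined by the normalized functions $Z^{f_1,\dots,f_k}$, $1\le k\le\ell$. In the multilayer stochastic heat equation of \cite{OW}, the $f_k$ are the logarithms of the layers, and $Z^{f_1,\dots,f_k}$ evolves by the kernel $Z_k$. We therefore call the law of $f$ \emph{multilayer stationary} if these $\ell$ normalized functions keep their joint law when evolved with the same noise. Independent Brownian motions with a common drift were found to be stationary in \cite{BLD}.

\begin{corollary}\label{cor:multi}
For $\vec c\in\R^\ell$, let $\nu_{\vec c}$ be the law of independent Brownian motions with drifts $c_1,\dots,c_\ell$, not necessarily ordered. The multilayer stationary laws are exactly the mixtures of the $\nu_{\vec c}$.
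\end{corollary}

\begin{remark}[Coinciding points]
The function $K_t(\vec x,\vec y)/\Delta(\vec x)\Delta(\vec y)$ extends to a positive continuous function on $\Wb^2$ \cite{LW}. Our estimates are uniform up to the walls, so Theorems \ref{thm:conv} and \ref{thm:scale} pass to this extension. By \eqref{eq:diag} and Proposition \ref{prop:law}, the recentred logarithms of the layers, started from a point at time $-t$, converge almost surely to independent Brownian motions.
\end{remark}

\begin{remark}[Both ends]
Fix $\vec x,\vec r,\vec y,\vec z\in\W$ and write
\[
\frac{K_t(\vec x,\vec y)}{K_t(\vec r,\vec z)}=\frac{K_t(\vec x,\vec y)}{K_t(\vec x,\vec z)}\cdot\frac{K_t(\vec x,\vec z)}{K_t(\vec r,\vec z)} .
\]
By Theorem \ref{thm:conv}, replacing $t$ by $t/2$ in the first factor changes it by $o(1)$. It then depends only on the noise in $[-t/2,0]$. By time reversal, the second factor is within $o(1)$ in probability of a function of the noise in $[-t,-t/2]$. Hence the factors converge jointly to independent $\mu_{\vec0}$ ratios, as stated in \cite{BLD}.
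\end{remark}

\begin{remark}[Optimality of the scale]\label{rem:sharp}
Fix $\vec x\in\W$ with $x_i=-x_{\ell+1-i}$, and let $Y(r)=\log K_t(\vec x,\vec x+r\vec1)+\ell r^2/2t$. By the symmetries in (K1) below, $Y$ is stationary and has the law of $Y(-\,\cdot)$. So $Y(r)-Y(0)$ is symmetric, and
\[
\PP\Big(\log\frac{K_t(\vec x,\vec x+r\vec1)}{K_t(\vec x,\vec x)}\le-\frac{\ell r^2}{2t}\Big)\ge\frac12 .
\]
Under $\mu_{\vec0}$, the same logarithmic ratio equals $\sum_iB_i(r)$ plus a tight term. For $r=ct^{2/3}$ with $c>0$, the corresponding probability tends to $\PP(\mathcal N(0,1)\le-\sqrt{\ell c^3}/2)<\frac12$. Thus the approximation fails at distance $ct^{2/3}$, even in law.
\end{remark}

\subsection{Method}
For Theorems \ref{thm:conv} and \ref{thm:scale} we squeeze $K_t(\vec x,\cdot)$ between two stationary solutions whose directions are distinct and close to $\vec a$. For one path this is a standard argument, see \cite{GRSY,JRS}, and \cite{BBS,RSS} for lattice versions on the scale $t^{2/3}$. For several paths we obtain the required monotonicity from the log-supermodularity of totally positive minors. We also need a bound on $d_R(\Phi^{\vec a},\Phi^{\vec a'})$ that does not degenerate when directions merge. It comes from writing the joint law of \cite{GRSS} with the directions in an arbitrary order. Related zero-temperature structures are the multi-path Busemann functions of Dauvergne and Vir\'ag \cite{DV} and the permutation invariance of \cite{BEMSS}.

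For the classification, the difficulty is that a stationary solution could be a superposition of many directions, possibly a continuum of them. We show that, for any initial data, the polymer measure selects a single direction, and that this direction is asymptotically independent of the noise near the endpoints. The proof shifts the noise by a function spread evenly over many dyadic scales, and integrates by parts. The use of many scales is inspired by the variance bound of Newman and Piza \cite{NP}. The use of Gaussian perturbations to exclude coexistence of states goes back to Aizenman and Wehr \cite{AW}.

\section{A stationary model in every direction}\label{sec:stat}

\subsection{Preliminary notations and known results}
Let $p_t(x,y)$ be the heat kernel, and let $\gamma_\alpha$ denote a Gamma variable of shape $\alpha$. A positive continuous function $g$ on $\R$ has \emph{slope} $c$ if $y^{-1}\log g(y)\to c$ as $|y|\to\infty$. If $e^f$ has slope $b$ and $g$ has slope $c\ne b$, define
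\[
I_fg(y)=e^{f(y)}\int_{-\infty}^ye^{-f}g\quad\text{if }b<c,\qquad\quad I_fg(y)=e^{f(y)}\int_y^{\infty}e^{-f}g\quad\text{if }b>c .
\]
Then $I_fg$ has slope $c$. For independent Brownian motions $B_k$ with distinct drifts $c_k$, put
\begin{equation}\label{eq:g}
g_k=I_{B_1}\cdots I_{B_{k-1}}e^{B_k}.
\end{equation}
A \emph{perturbation} is a bounded measurable function $h$ on $\R^2$ with compact support. We write $Y[\eta+h]$ for a functional $Y$ evaluated at the shifted noise, and $\mathcal E(h)=\exp(\eta(h)-\frac12\|h\|_2^2)$. The Cameron--Martin formula reads $\E\,Y[\eta+h]=\E[\mathcal E(h)Y]$. The variables $\mathcal E(h)$ span a dense subspace of $L^2(\sigma(\eta))$.

We use the following results.

\begin{itemize}
\item[(K1)] \cite{AJRS} The field $Z$ is continuous, has moments of all orders, and satisfies the Chapman--Kolmogorov equation. The kernel $Z(\cdot,s|\cdot,t)$ depends only on the noise in $[s,t]$. Almost surely $Z_\ell>0$ for all $\ell$ and all arguments (see also \cite{LW}). The law of the field $Z(x,s|y,t)/p_{t-s}(x,y)$, $x,y\in\R$, depends only on $t-s$. It is invariant under the maps sending $(x,y)$ to $(x+b,y+b')$, to $(-x,-y)$ and to $(y,x)$. The point-to-point polymer measures are carried by continuous paths.

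\item[(K2)] \cite{OW} The determinant $Z_\ell$ is given by the chaos expansion over non-intersecting Brownian bridges. Equivalently, for every perturbation $h$, $\E\,Z_\ell[\eta+h]$ is the Feynman--Kac kernel $p_\ell^h$ of $\ell$ Brownian motions killed upon collision, in the potential $\sum_ih(x_i,s)$.

\item[(K3)] \cite{JRS} For each $a\in\R$, almost surely, the limit
\[
\phi^a(y,s)=\lim_{t\to\infty}\frac{Z(x_t,-t|y,s)}{Z(x_t,-t|0,0)}\in(0,\infty)
\]
exists locally uniformly, and is the same for all families with $x_t/t\to a$. It satisfies $\phi^a(y,s)=\int\phi^a(x,r)Z(x,r|y,s)\,dx$ for $r<s$.

\item[(K4)] \cite[Theorem 1.1 and Section 1.2]{GRSS} If $c_1<\dots<c_n$, then $(\phi^{c_k}(\cdot,0))_{k\le n}$ has the law of $(g_k/g_k(0))_{k\le n}$. In particular $\log\phi^a(\cdot,0)$ is a Brownian motion with drift $a$.

\item[(K5)] Let $B,B'$ be independent Brownian motions with drifts $b<b'$, and let $A(y)=\int_{-\infty}^ye^{B'-B}$. Then $B+\log(A/A(0))$ and $B'-\log(A/A(0))$ are independent Brownian motions with drifts $b'$ and $b$ \cite{OY}. Moreover $1/A(0)$ has the law of $\gamma_{b'-b}$ \cite{Duf}.

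\item[(K6)] We have $t^{-1}\log Z(0,-t|0,0)\to-1/24$ in probability \cite{ACQ}. If $B$ is a standard Brownian motion independent of $\eta$, then $\Var\log\int e^{B(x)}Z(x,-t|0,0)\,dx\le Ct^{2/3}$ for all large $t$ \cite{BQS}.

\item[(K7)] (Holley--Preston inequality, see \cite{KR}.) If two probability densities on $\R^\ell$ satisfy $q(\vec z\wedge\vec z')\,q'(\vec z\vee\vec z')\ge q(\vec z)\,q'(\vec z')$ for all $\vec z,\vec z'$, then $q'$ stochastically dominates $q$.
\end{itemize}

The next lemma collects consequences of total positivity. Inequalities of this kind are classical \cite{Pin,Ska}, and a proof is in the Appendix.

\begin{lemma}\label{lem:TP}
Fix $s<t$ and omit the times from the notation. For all points of $\W$:
\begin{enumerate}
\item[(i)] $Z_\ell(\vec x|\vec y)\le\prod_iZ(x_i|y_i)$.
\item[(ii)] $Z_\ell(\vec x\wedge\vec x'|\vec y\wedge\vec y')\,Z_\ell(\vec x\vee\vec x'|\vec y\vee\vec y')\ge Z_\ell(\vec x|\vec y)\,Z_\ell(\vec x'|\vec y')$. In particular, if $\vec y\le\vec y'$, then $Z_\ell(\vec x|\vec y')/Z_\ell(\vec x|\vec y)$ is non-decreasing in $\vec x$.
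\item[(iii)] With $\vec e_1,\dots,\vec e_\ell$ the standard basis,
\[
\frac{Z_\ell(\vec x|\vec y+\vec e_\ell)}{Z_\ell(\vec x|\vec y)}\ge\frac{Z(x_\ell|y_\ell+1)}{Z(x_\ell|y_\ell)},\qquad
\frac{Z_\ell(\vec x|\vec y-\vec e_1)}{Z_\ell(\vec x|\vec y)}\ge\frac{Z(x_1|y_1-1)}{Z(x_1|y_1)} .
\]
\end{enumerate}
\end{lemma}

\subsection{Directions in an arbitrary order}
For continuous $f$, let $L_fg=e^f(e^{-f}g)'$, defined when $e^{-f}g\in C^1$, and let $J_fg(y)=e^{f(y)}\int_0^ye^{-f}g$. The space
\[
V(f_1,\dots,f_k)=\ker L_{f_k}\cdots L_{f_1}
\]
has the basis $\psi_i=J_{f_1}\cdots J_{f_{i-1}}e^{f_i}$, $1\le i\le k$.

\begin{lemma}\label{lem:V}
(i) On $\mathbb W_k$ we have $\det(\psi_i(y_j))_{i,j\le k}=Z^{f_1,\dots,f_k}(\vec y)$. Hence any basis of $V(f_1,\dots,f_k)$ gives a non-zero multiple of this function.

(ii) If $A>0$ and $A'=e^{f_2-f_1}$, then $L_{f_2}L_{f_1}=L_{f_2-\log A}\,L_{f_1+\log A}$, with equal domains.
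\end{lemma}

\begin{proof}
(i) Take the factor $e^{f_1(y_j)}$ out of column $j$, so that the first row consists of ones. Subtracting consecutive columns gives
\[
\det(\psi_i(y_j))=e^{\sum_jf_1(y_j)}\int_{y_j\le z_j\le y_{j+1}}e^{-\sum_jf_1(z_j)}\det(\tilde\psi_i(z_j))_{i,j\le k-1}\,d\vec z,
\]
where the $\tilde\psi_i$ are built from $f_2,\dots,f_k$. The integral \eqref{eq:Zf} satisfies the same recursion.

(ii) Write $g=e^{f_1}u$. Both operators require $u\in C^1$; set $w=u'/A'$. The left operator gives $e^{f_2}w'$. The right one gives $e^{f_2}A^{-1}(Aw-u)'$. Now $Aw-u\in C^1$ if and only if $w\in C^1$, and then $(Aw-u)'=Aw'$.
\end{proof}

\begin{proposition}\label{prop:order}
Statement (K4) holds for distinct $c_1,\dots,c_n$ listed in any order.
\end{proposition}

\begin{proof}
Since $L_fI_fg=\pm g$, we have $g_k\in V(B_1,\dots,B_k)$, and $g_k$ has slope $c_k$. In a non-trivial linear combination of $g_1,\dots,g_n$, the largest slope present dominates at $+\infty$ and the smallest dominates at $-\infty$. Therefore the $g_k$ form a basis of $V=V(B_1,\dots,B_n)$. Moreover $g_k/g_k(0)$ is the only positive element of $V$ that has slope $c_k$ and equals $1$ at $0$.

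Suppose that $c_j<c_{j+1}$, and transform $(B_j,B_{j+1})$ as in (K5). The result is again a family of independent Brownian motions, with the two drifts exchanged. By Lemma \ref{lem:V}(ii), $V$ is unchanged. So the normalized function attached to each slope is unchanged. Every order is reached from the increasing one by such exchanges.
\end{proof}

For $\vec a\in\W$, define
\[
D^{\vec a}(\vec y,s)=\det\big(\phi^{a_i}(y_j,s)\big)_{i,j=1}^\ell,\qquad\Phi^{\vec a}=D^{\vec a}(\cdot,0)/D^{\vec a}(\vec o,0).
\]
By (K3), $D^{\vec a}(\cdot,s)$ is a limit of positive multiples of $Z_\ell(\vec at,-t|\cdot,s)$. It is therefore non-negative and log-supermodular, and it is at most $\prod_i\phi^{a_i}(y_i,s)$. By (K4) and Lemma \ref{lem:V}(i), $D^{\vec a}(\cdot,0)$ does not vanish and $\Phi^{\vec a}$ has law $\mu_{\vec a}$. The Cauchy--Binet formula gives
\begin{equation}\label{eq:eternal}
D^{\vec a}(\vec y,0)=\int_{\W}D^{\vec a}(\vec x,-t)K_t(\vec x,\vec y)\,d\vec x .
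\end{equation}

\subsection{Coinciding directions}
The constant in the next estimate does not depend on the gaps between directions.

\begin{proposition}\label{prop:cont}
The family $\Phi^{\vec a}$ extends to $\vec a\in\Wb$ in such a way that, for all $\vec a,\vec a'\in\Wb$ and $R,L\ge1$, the distance $d_R(\Phi^{\vec a},\Phi^{\vec a'})$ is almost surely finite and
\begin{equation}\label{eq:cont}
\PP\big(d_R(\Phi^{\vec a},\Phi^{\vec a'})>e^{-L}\big)\le C_\ell\,|\vec a-\vec a'|\,(L+\sqrt R).
\end{equation}
\end{proposition}

\begin{proof}
First let $\vec a,\vec a'\in\W$ differ in one coordinate, equal to $b$ and $b+\eps$ respectively, with $\eps>0$. Apply Proposition \ref{prop:order} with the $\ell-1$ common directions first, then $b$, then $b+\eps$. Let $W=B_{\ell+1}-B_\ell$ and $A(y)=\int_{-\infty}^ye^W$, so that $I_{B_\ell}e^{B_{\ell+1}}=e^{B_\ell}A$. By Lemma \ref{lem:V}(i), jointly in law,
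\[
\Phi^{\vec a}\propto Z^{B_1,\dots,B_{\ell-1},B_\ell},\qquad\Phi^{\vec a'}\propto Z^{B_1,\dots,B_{\ell-1},B_\ell+\log A}.
\]
In \eqref{eq:Zf} the last function appears only through $e^{f_\ell(z_1^1)}$, and $y_1\le z_1^1\le y_\ell$. So the ratio of the two right-hand sides lies between $A(y_1)$ and $A(y_\ell)$. Consequently
\[
d_R(\Phi^{\vec a},\Phi^{\vec a'})\le\log\frac{A(R)}{A(-R)}\le N\gamma,\qquad N=\int_{-R}^Re^{W(z)-W(-R)}dz,\qquad\gamma=\frac{e^{W(-R)}}{A(-R)} .
\]
The variables $N$ and $\gamma$ are independent, and $\gamma$ has the law of $\gamma_\eps$ by (K5).

We may assume $\eps\sqrt R\le1$, since otherwise \eqref{eq:cont} is trivial. Then
\[
\E\log^+N\le\log(2R)+2\eps R+C\sqrt R\le C'\sqrt R .
\]
The Gamma density gives $\PP(\gamma_\eps>e^{-s})\le2\eps(1+s^+)$ for $\eps\le1$. Conditioning on $N$, we get $\PP(N\gamma>e^{-L})\le2\eps(1+L+C'\sqrt R)$.

Any two points $\vec a,\vec a'\in\W$ can be joined to $\vec a\vee\vec a'$ inside $\W$ by raising one coordinate at a time, starting with the last. This takes at most $2\ell$ steps, and the triangle inequality gives \eqref{eq:cont} on $\W$. Thus $\vec a\mapsto\Phi^{\vec a}$ is uniformly continuous in probability for each $d_R$. It extends to $\Wb$, and \eqref{eq:cont} passes to the limit.
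\end{proof}

\begin{proposition}\label{prop:law}
Let $\vec c\in\R^\ell$, let $\vec a^k$ be the increasing rearrangement of $(c_1,\dots,c_k)$, and let $B$ have law $\nu_{\vec c}$. Then $(\Phi^{\vec a^k})_{k\le\ell}$ has the joint law of the normalized functions $(Z^{B_1,\dots,B_k})_{k\le\ell}$. The law $\nu_{\vec c}$ is multilayer stationary. In particular, for every $\vec a\in\Wb$, $\Phi^{\vec a}$ has law $\mu_{\vec a}$ and $\mu_{\vec a}$ is stationary.
\end{proposition}

\begin{proof}
Suppose that the $c_i$ are distinct. The first claim follows from Proposition \ref{prop:order} and Lemma \ref{lem:V}(i). By (K3), the normalized functions $D^{\vec a^k}(\cdot,-t)$ depend only on the noise before time $-t$, and their joint law does not depend on $t$. Stationarity then follows from \eqref{eq:eternal}.

For general $\vec c$, take vectors $\vec c\,'\to\vec c$ with distinct entries, and add these drifts to one fixed family of driftless Brownian motions. The functions \eqref{eq:Zf} converge pointwise, and \eqref{eq:cont} gives the first claim. They are also bounded by $C_1e^{C_2|\vec x|}$, with $C_2$ deterministic and $C_1$ almost surely finite. By (K2), $\E K_t(\vec x,\vec y)=\det(p_t(x_i,y_j))$, so $\int e^{C_2|\vec x|}K_t(\vec x,\vec y)\,d\vec x<\infty$ almost surely. Stationarity passes to the limit by dominated convergence.
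\end{proof}

\section{Very long polymers}\label{sec:long}

\subsection{Comparison with stationary polymers}
For $\vec b,\vec y\in\W$, consider the probability measure
\[
\pi^{\vec b}_{t,\vec y}(d\vec x)=\frac{D^{\vec b}(\vec x,-t)K_t(\vec x,\vec y)}{D^{\vec b}(\vec y,0)}\,d\vec x .
\]
Its density is log-supermodular in $\vec x$. By Lemma \ref{lem:TP}(ii) and (K7), it is stochastically increasing in $\vec y$. Write $\pi^b_{t,y}$ for the case $\ell=1$. Lemma \ref{lem:TP}(i) gives
\begin{equation}\label{eq:dom}
\pi^{\vec b}_{t,\vec y}\le\kappa(\vec b,\vec y)\bigotimes_{i=1}^\ell\pi^{b_i}_{t,y_i},\qquad\text{where}\quad\kappa(\vec b,\vec y)=\frac{\prod_i\phi^{b_i}(y_i,0)}{D^{\vec b}(\vec y,0)}\ge1 .
\end{equation}
Note that $\kappa$ does not depend on $t$. Let $q_{t,\eps}(b,y)=\pi^b_{t,y}(|x-y-bt|>\eps t)$.

Fix $\vec a\in\Wb$, $\eps>0$ and $R\ge1$. We want to bound
\[
\Xi_{t,\eps,R}(\vec a)=\sup_{\vec x\in\W:\ |\vec x-\vec at|\le\eps t}d_R\big(K_t(\vec x,\cdot),\Phi^{\vec a}\big).
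\]
Define four points of $\W$ by
\[
a_i^+=a_i+4i\eps,\qquad a_i^-=a_i-4(\ell+1-i)\eps,\qquad\vec u=\vec o-(R+\ell)\vec1,\qquad\vec v=\vec o+R\vec1 .
\]
Write $\Phi^\pm=\Phi^{\vec a^\pm}$, and set
\[
\theta^+=\kappa(\vec a^+,\vec u)\sum_iq_{t,\eps}(a_i^+,u_i),\qquad\theta^-=\kappa(\vec a^-,\vec v)\sum_iq_{t,\eps}(a_i^-,v_i).
\]

\begin{proposition}\label{prop:squeeze}
If $R+\ell\le2\eps t$ and $\theta^\pm<1$, then
\[
\Xi_{t,\eps,R}(\vec a)\le-\log(1-\theta^+)-\log(1-\theta^-)+d_R(\Phi^+,\Phi^-)+d_R(\Phi^+,\Phi^{\vec a}).
\]
\end{proposition}

\begin{proof}
Let $|\vec x-\vec at|\le\eps t$. Then
\[
a_i^-t+v_i+\eps t\le x_i\le a_i^+t+u_i-\eps t\qquad\text{for all }i.
\]
Take $\vec y\le\vec y'$ in $\W\cap[-R,R]^\ell$, so that $\vec u\le\vec y\le\vec y'\le\vec v$. By monotonicity and \eqref{eq:dom},
\[
\pi^{\vec a^+}_{t,\vec y}(\{\vec x':\vec x'\ge\vec x\})\ge1-\theta^+,\qquad\pi^{\vec a^-}_{t,\vec y'}(\{\vec x':\vec x'\le\vec x\})\ge1-\theta^- .
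\]
The function $\rho=K_t(\cdot,\vec y')/K_t(\cdot,\vec y)$ is non-decreasing. Hence \eqref{eq:eternal} yields
\[
\frac{\Phi^+(\vec y')}{\Phi^+(\vec y)}=\int\rho\,d\pi^{\vec a^+}_{t,\vec y}\ge(1-\theta^+)\rho(\vec x),\qquad
\frac{\Phi^-(\vec y)}{\Phi^-(\vec y')}=\int\frac1\rho\,d\pi^{\vec a^-}_{t,\vec y'}\ge\frac{1-\theta^-}{\rho(\vec x)} .
\]
With $\zeta=\log(K_t(\vec x,\cdot)/\Phi^+)$, this gives
\[
\log(1-\theta^-)-d_R(\Phi^+,\Phi^-)\le\zeta(\vec y')-\zeta(\vec y)\le-\log(1-\theta^+).
\]
For arbitrary $\vec y,\vec z$ in the box, apply the lower bound to the pair $\vec y\le\vec y\vee\vec z$ and the upper bound to the pair $\vec z\le\vec y\vee\vec z$. This bounds $\zeta(\vec y)-\zeta(\vec z)$, and so $d_R(K_t(\vec x,\cdot),\Phi^+)$. The triangle inequality concludes.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conv}}
For fixed $b,y,\eps$ we have $q_{t,\eps}(b,y)\to0$ almost surely. This is known from \cite{JRS}, and we recall a short argument. For $b'>b$ and $y'>y$, Lemma \ref{lem:TP}(ii) gives
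\[
\frac{\phi^b(y',0)}{\phi^b(y,0)}\ge\pi^b_{t,y}(x\ge b't)\,\frac{Z(b't,-t|y',0)}{Z(b't,-t|y,0)} .
\]
Let $t\to\infty$ and then $y'\to\infty$. Since $\phi^{b'}(\cdot,0)$ has a larger slope than $\phi^b(\cdot,0)$, we get $\pi^b_{t,y}(x\ge b't)\to0$. The lower tail is symmetric.

Thus $\theta^\pm\to0$ almost surely. By Propositions \ref{prop:squeeze} and \ref{prop:cont}, the variable
\[
\omega_{\eps,R}(\vec a)=\limsup_{t\to\infty}\Xi_{t,\eps,R}(\vec a)
\]
is almost surely finite, and for $L\ge1$,
\begin{equation}\label{eq:omega}
\sup_{\vec a\in\Wb}\PP\big(\omega_{\eps,R}(\vec a)>e^{-L}\big)\le C_\ell\,\eps\,(L+\sqrt R).
\end{equation}
As $\eps\downarrow0$, $\omega_{\eps,R}(\vec a)$ decreases. By \eqref{eq:omega}, its limit is $0$ almost surely, for every integer $R$. This is the claimed convergence, and Proposition \ref{prop:law} identifies the law of $\Phi^{\vec a}$.\qed

\subsection{The scale $t^{2/3}$}
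We need quantitative bounds on the two factors of $\theta^\pm$.

\begin{lemma}\label{lem:quant}
(i) For $t$ large, $\eps\ge t^{-1/3}$ and all $b,y$, we have $\PP\big(q_{t,\eps}(b,y)>2e^{-\eps^2t/4}\big)\le C/(\eps^3t)$.

(ii) Let $\eps\le1$, and let $\vec b\in\W$ satisfy $|\vec b|\le M$ and $b_{i+1}-b_i\ge\eps$. Then $\E\log\kappa(\vec b,\vec o+r\vec1)\le C_{\ell,M}/\eps$ for all $r\in\R$.
\end{lemma}

\begin{proof}
(i) The measure $\pi^b_{t,y}$ has density proportional to $e^{B(x)+bx}Z(x,-t|y,0)$, where $B$ is a standard Brownian motion independent of this kernel. By (K1), the law of $q_{t,\eps}(b,y)$ does not depend on $(b,y)$, so we take $b=y=0$. Let
\[
\Lambda(\lambda)=\log\int e^{B(x)+\lambda x}Z(x,-t|0,0)\,dx .
\]
Shifting $x$ by $\lambda t$ shows that $\Lambda(\lambda)-B(\lambda t)-\lambda^2t/2$ has the law of $\Lambda(0)$. By (K6), $\Lambda(\pm\eps)-\Lambda(0)$ has mean $\eps^2t/2$ and variance at most $C(t^{2/3}+\eps t)\le2C\eps t$. By Chebyshev's inequality it is at most $3\eps^2t/4$, outside an event of probability $C'/(\eps^3t)$. Finally,
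\[
\pi^0_{t,0}(\pm x>\eps t)\le\exp\big(-\eps^2t+\Lambda(\pm\eps)-\Lambda(0)\big).
\]

(ii) Use (K4) with drifts $\vec b$. The law of $\kappa$ does not depend on $r$, since Brownian increments are stationary. Take $r=0$. We have $g_k-\psi_k\in V(B_1,\dots,B_{k-1})$, so $\det(g_i(o_j))=Z^B(\vec o)$. Therefore $\kappa(\vec b,\vec o)$ has the law of $\prod_kg_k(k)/Z^B(\vec o)$.

By \eqref{eq:Zf}, $\E|\log Z^B(\vec o)|\le C_{\ell,M}$. Applying (K5) successively to the $k-1$ integrals in \eqref{eq:g}, starting with the innermost, gives
\[
\E\log g_k(k)=kb_k-\sum_{j<k}\E\log\gamma_{b_k-b_j}.
\]
It remains to use $-\E\log\gamma_\alpha\le1+1/\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scale}]
Let $\delta=R/t^{2/3}$. By enlarging $C$, we may assume that $\delta$ is smaller than any given constant. Then $t\ge\delta^{-3/2}$ is large. Choose $\eps=\delta^{-1/8}t^{-1/3}$, so that
\[
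\frac1{\eps^3t}=\eps\sqrt R=\delta^{3/8},\qquad\eps^2t=\delta^{-3/4}\sqrt R,\qquad\eps t\ge t^{2/3}.
\]
In particular $\eps\le1$ and $R+\ell\le2\eps t$.

By Lemma \ref{lem:quant} and Markov's inequality, outside an event of probability $C\delta^{3/8}$, both factors $\kappa$ in $\theta^\pm$ are at most $e^{\eps^2t/8}$ and all the $q_{t,\eps}$ are at most $2e^{-\eps^2t/4}$. Then
\[
\theta^\pm\le2\ell e^{-\eps^2t/8}\le\tfrac18e^{-\sqrt R}.
\]
By \eqref{eq:cont} with $L=\sqrt R+2$, the last two terms in Proposition \ref{prop:squeeze} are each at most $\frac14e^{-\sqrt R}$, outside another event of probability $C\delta^{3/8}$. Off these two events, $\Xi_{t,\eps,R}(\vec a)\le e^{-\sqrt R}$.
\end{proof}

\section{Classification of stationary measures}\label{sec:class}

\subsection{Polymer measures and shifts of the noise}
Let $Q^t_{\vec x,\vec y}$ be the law of $\ell$ non-intersecting polymers $(\vec X(r))_{0\le r\le t}$, where $\vec X(r)$ is the position at time $-r$, $\vec X(0)=\vec y$ and $\vec X(t)=\vec x$. Its finite-dimensional densities are products of kernels $Z_\ell$, divided by $K_t(\vec x,\vec y)$. By Lemma \ref{lem:TP}(i),
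\begin{equation}\label{eq:Qdom}
Q^t_{\vec x,\vec y}\le\frac{\prod_iZ(x_i,-t|y_i,0)}{K_t(\vec x,\vec y)}\ \bigotimes_{i=1}^\ell Q^t_{x_i,y_i}
\end{equation}
for all finite-dimensional marginals. Hence $Q^t_{\vec x,\vec y}$ is carried by continuous paths. In the setting of Theorem \ref{thm:limits}, let
\[
Q_n^{\vec y}=\frac1{U_n(\vec y)}\int F_n(d\vec x)K_{t_n}(\vec x,\vec y)\,Q^{t_n}_{\vec x,\vec y},\qquad Q_n=Q_n^{\vec o},\qquad\vec A=\frac{\vec X(t_n)}{t_n}.
\]
Let $\vec X,\vec X'$ be two independent samples from $Q_n$, with directions $\vec A,\vec A'$. We write $\mathbf P_n$ and $\mathbf E_n$ for the joint law of these samples, $\eta$ and $F_n$. Thus $m_n$ is the law of $\vec A$ under $\mathbf P_n$.

\begin{lemma}\label{lem:tilt}
Let $h$ be a perturbation and $H=\sum_i\int_0^{t_n}h(X_i(r),-r)\,dr$. Almost surely,
\begin{equation}\label{eq:tilt}
Q_n[\eta+h]=\frac{e^H\,Q_n}{Q_n(e^H)} .
\end{equation}
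Moreover $\E\Var_{Q_n}(H)\le\|h\|_2\,\|H\|_\infty$.
\end{lemma}

\begin{proof}
We first show that, for fixed arguments and with $H$ integrated over $[0,t]$,
\begin{equation}\label{eq:FK}
K_t(\vec x,\vec y)[\eta+h]=K_t(\vec x,\vec y)\,Q^t_{\vec x,\vec y}(e^H)\quad\text{almost surely}.
\end{equation}
Both sides are in $L^2$. Multiply them by $\mathcal E(h')$ and take expectations. By (K2), the left side gives $p_\ell^{h+h'}$. On the right, expand $e^H$ in time-ordered integrals. Each term is an integral of a product of kernels $Z_\ell$ over disjoint time intervals, with the bounded potential $\sum_ih(z_i,-r)$ inserted between them. By independence and (K2), the expectation replaces each kernel by $p_\ell^{h'}$. The resulting series is the Duhamel expansion of $p_\ell^{h+h'}$. Since $h'$ is arbitrary, \eqref{eq:FK} follows.

Apply \eqref{eq:FK} to each factor in the finite-dimensional densities of $Q_n$. Fubini's theorem and the Markov property of $Q_n$ give \eqref{eq:tilt}.

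Since $F_n$ is independent of $\eta$, the Cameron--Martin formula now gives
\[
\E\,\frac{Q_n(He^{uH})}{Q_n(e^{uH})}=\E\big[\mathcal E(uh)\,Q_n(H)\big],\qquad u\in\R .
\]
As $H$ is bounded, we may differentiate at $u=0$. We obtain $\E\Var_{Q_n}(H)=\E[\eta(h)Q_n(H)]$, which is at most $\|h\|_2\|H\|_\infty$.
\end{proof}

\subsection{Long polymers are straight}

\begin{lemma}\label{lem:tight}
For each $\vec y\in\W$, $\ \lim_{M\to\infty}\sup_n\E\,Q_n^{\vec y}(|\vec A|>M)=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:TP}(iii), and Lemma \ref{lem:TP}(ii) for one path,
\[
\frac{U_n(\vec y+\vec e_\ell)}{U_n(\vec y)}\ge Q_n^{\vec y}(A_\ell\ge M)\,\frac{Z(Mt_n,-t_n|y_\ell+1,0)}{Z(Mt_n,-t_n|y_\ell,0)} .
\]
The left side is tight by assumption. By (K3) and (K4), the last ratio converges in law to $e^{M+\mathcal N(0,1)}$. Hence $\limsup_n\E\,Q_n^{\vec y}(A_\ell\ge M)\to0$ as $M\to\infty$. The event $A_1\le-M$ is treated in the same way, with $\vec y-\vec e_1$.
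\end{proof}

\begin{lemma}\label{lem:straight}
For each $\sigma\in(0,1)$, $\ |\vec X(\sigma t_n)/t_n-\sigma\vec A|\to0$ in $\mathbf P_n$-probability.
\end{lemma}

\begin{proof}
Fix $\eps>0$. Consider first one path. We have
\[
Q^t_{0,0}\big(e^{\eps X(\sigma t)}\big)=\frac{\int Z(0,-t|z,-\sigma t)\,e^{\eps z}\,Z(z,-\sigma t|0,0)\,dz}{Z(0,-t|0,0)} .
\]
After division by heat kernels, the two factors $Z$ in the integral are independent and stationary in $z$. Completing the square shows that the numerator has the law of $e^{\eps^2\sigma(1-\sigma)t/2}Z(0,-t|0,0)$. By (K6) and Markov's inequality, $Q^t_{0,0}(X(\sigma t)>\eps t)\to0$ in probability. By shear invariance, for all $b,c\in\R$,
\begin{equation}\label{eq:straight1}
Q^t_{bt,ct}\big(X(\sigma t)>(\sigma b+(1-\sigma)c+\eps)t\big)\to0\quad\text{in probability}.
\end{equation}

Next let $\vec b,\vec c\in\W$. By (K1) and (K6),
\[
t^{-1}\log Z(b_it,-t|c_jt,0)\to-\tfrac1{24}-\tfrac12(b_i-c_j)^2\quad\text{in probability}.
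\]
By the strict rearrangement inequality, the diagonal term dominates the determinant $K_t(\vec bt,\vec ct)$. So the prefactor in \eqref{eq:Qdom} tends to $1$ in probability, and \eqref{eq:straight1} holds for each coordinate $X_i$ under $Q^t_{\vec bt,\vec ct}$, with $b_i,c_i$ in place of $b,c$.

Finally, fix $M$ and take $\vec c=\eps\vec o/\ell$. By compactness there is a finite subset of $\W$ such that every $\vec x\in\W$ with $|\vec x|\le Mt$ satisfies $\vec x\le\vec bt\le\vec x+\eps t\vec1$ for some $\vec b$ in this subset. For large $t$ we also have $\vec o\le\vec ct$. By Lemma \ref{lem:TP}(ii) and (K7), the law of $\vec X(\sigma t)$ under $Q^t_{\vec x,\vec o}$ is stochastically dominated by its law under $Q^t_{\vec bt,\vec ct}$. Therefore, for each $i$,
\[
\sup_{|\vec x|\le Mt}Q^t_{\vec x,\vec o}\big(X_i(\sigma t)>\sigma x_i+2\eps t\big)\to0\quad\text{in probability}.
\]
The lower bound is symmetric. Lemma \ref{lem:tight} removes the restriction $|\vec x|\le Mt$.
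\end{proof}

\subsection{Selection of a single direction}
The next proposition is the key step. It holds for any initial data allowed in Theorem \ref{thm:limits}.

\begin{proposition}\label{prop:select}
(i) $|\vec A-\vec A'|\to0$ in $\mathbf P_n$-probability.

(ii) Suppose that $m_n\to m$. If $E\subset\R^\ell$ is a Borel set with $m(\partial E)=0$ and $Y\in L^2(\sigma(\eta))$, then
\[
\mathbf E_n\big[Y\,\mathbf 1_{\vec A\in E}\big]\to m(E)\,\E Y .
\]
\end{proposition}

\begin{proof}
(i) Let $g$ be continuous with compact support, and let $G(\vec a)=\sum_ig(a_i)$. For $L>0$, use the perturbation
\[
h(x,-r)=\frac1{Lr}\,g\Big(\frac xr\Big)\,\mathbf 1\{e^{-L}t_n\le r\le t_n\}.
\]
Then
\[
\|h\|_2^2=\frac{\|g\|_2^2}L,\qquad H=\frac1L\int_{e^{-L}}^1G\Big(\frac{\vec X(\sigma t_n)}{\sigma t_n}\Big)\frac{d\sigma}\sigma,\qquad\|H\|_\infty\le\ell\|g\|_\infty .
\]
By Lemma \ref{lem:straight} and dominated convergence, $\mathbf E_n|H-G(\vec A)|^2\to0$ for fixed $L$. Lemma \ref{lem:tilt} therefore gives
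\[
\limsup_n\mathbf E_n|G(\vec A)-G(\vec A')|^2=2\limsup_n\E\Var_{Q_n}(H)\le\frac{2\ell\,\|g\|_\infty\|g\|_2}{\sqrt L}.
\]
Let $L\to\infty$. The pair $(\vec A,\vec A')$ is tight by Lemma \ref{lem:tight}. Any limit point $(\vec a,\vec a')$ satisfies $\sum_ig(a_i)=\sum_ig(a_i')$ almost surely, for all $g$ in a countable dense set. Both vectors are ordered, so $\vec a=\vec a'$.

(ii) Let $q_n=Q_n(\vec A\in E)$. By (i), $\E[q_n(1-q_n)]=\mathbf P_n(\vec A\in E,\ \vec A'\notin E)\to0$. Now fix a perturbation $h$ that does not depend on $n$. Then $\|H\|_\infty$ is bounded uniformly in $n$, and \eqref{eq:tilt} gives
\[
\big|q_n[\eta+h]-q_n\big|=\frac{\big|Q_n\big((\mathbf 1_{\vec A\in E}-q_n)e^H\big)\big|}{Q_n(e^H)}\le2e^{2\|H\|_\infty}q_n(1-q_n).
\]
Hence $\E[\mathcal E(h)q_n]=\E\,q_n[\eta+h]\to m(E)$. This is the claim for $Y=\mathcal E(h)$. The general case follows by density, since $0\le q_n\le1$.
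\end{proof}

\subsection{Proof of Theorem \ref{thm:limits}}
Tightness of $(m_n)$ is Lemma \ref{lem:tight}. Pass to a subsequence with $m_n\to m$. Fix $\vec y^1,\dots,\vec y^p\in\W$, and take $R$ such that these points and $\vec o$ lie in $[-R,R]^\ell$. Set
\[
\rho_n^j(\vec x)=\frac{K_{t_n}(\vec x,\vec y^j)}{K_{t_n}(\vec x,\vec o)} .
\]
Write $\rho^j$ and $\rho'^j$ for its values at $\vec X(t_n)$ and $\vec X'(t_n)$. Then $U_n(\vec y^j)/U_n(\vec o)=Q_n(\rho^j)$.

\emph{Step 1: the limit of $\rho^j$.} Tile $\R^\ell$ by cubes $E$ of side $\eps$ whose boundaries are $m$-null. In each cube that meets $\Wb$, choose a point $\vec b_E\in E\cap\Wb$. On the event $\{\vec A\in E\}$,
\[
\max_j|\log\rho^j-\log\Phi^{\vec b_E}(\vec y^j)|\le\Xi_{t_n,\eps,R}(\vec b_E).
\]
The variable $\omega_{\eps,R}(\vec b_E)$ is a function of $\eta$ that does not depend on $n$. So Proposition \ref{prop:select}(ii) gives, for $\delta>0$,
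\[
\limsup_n\mathbf P_n\big(\vec A\in E,\ \Xi_{t_n,\eps,R}(\vec b_E)>2\delta\big)\le m(E)\,\PP\big(\omega_{\eps,R}(\vec b_E)>\delta\big).
\]
By tightness we may sum over the cubes. By \eqref{eq:omega}, the sum tends to $0$ as $\eps\to0$.

Let $E(\vec A)$ be the cube containing $\vec A$. Again by Proposition \ref{prop:select}(ii), the finite-dimensional distributions of $\Phi^{\vec b_{E(\vec A)}}$ converge to those of $\sum_Em(E)\mu_{\vec b_E}$. Now let $\eps\to0$, using the continuity of $\vec a\mapsto\mu_{\vec a}$. We find that $(\rho^j)_{j\le p}$ converges in law to the corresponding marginal of $\int\mu_{\vec a}\,m(d\vec a)$.

By Proposition \ref{prop:select}(i), $\vec A$ and $\vec A'$ lie in the same cube with probability tending to one. The same estimates therefore give $\rho^j-\rho'^j\to0$ in $\mathbf P_n$-probability.

\emph{Step 2: the limit of $Q_n(\rho^j)$.} Let $S_n=\sup_{|\vec x|\le Mt_n}\rho_n^j(\vec x)$. For fixed $M$, $\limsup_nS_n<\infty$ almost surely, because finitely many cubes cover $[-M,M]^\ell$ and each $\omega_{\eps,R}(\vec b_E)$ is finite. Write $Q_n'$ for the average over $\vec X'$. On $\{|\vec A|\le M\}$,
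\[
|Q_n(\rho^j)-\rho^j|\le Q_n'\big(|\rho'^j-\rho^j|\wedge S_n\big)+\frac{U_n(\vec y^j)}{U_n(\vec o)}\,Q_n^{\vec y^j}(|\vec A|>M)+\rho^j\,Q_n(|\vec A|>M).
\]
For fixed $M$, the first term tends to $0$ in probability by Step 1. The other two are small in probability for large $M$, uniformly in $n$. This follows from Lemma \ref{lem:tight} and the tightness of $U_n(\vec y^j)/U_n(\vec o)$ and $\rho^j$. Hence $Q_n(\rho^j)-\rho^j\to0$ in probability, and Step 1 completes the proof.\qed

\begin{remark}\label{rem:joint}
The proof also applies to finitely many solutions driven by the same noise, with possibly different values of $\ell$. Take for $Q_n$ the product of their polymer measures, and for $\vec A$ the list of their directions. Proposition \ref{prop:select}(i) holds for each component, and \eqref{eq:tilt} holds for the product. Every joint limit is thus a mixture of the laws of families $(\Phi^{\vec a^k})_k$ with deterministic directions $\vec a^k$.
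\end{remark}

\subsection{Proof of Theorem \ref{thm:class}}
Mixtures of the $\mu_{\vec a}$ are stationary by Proposition \ref{prop:law}. Conversely, let $F$ have a stationary law. Apply Theorem \ref{thm:limits} with $F_n=F(\vec x)d\vec x$ and $t_n=n$. The law of $U_n/U_n(\vec o)$ does not depend on $n$, so the ratios are tight, and this law equals $\int\mu_{\vec a}\,m(d\vec a)$ for some $m$.

It remains to show that $m$ is unique. Let $B$ have drifts $\vec a\in\Wb$. We claim that almost surely, for all $\vec y\in\W$,
\begin{equation}\label{eq:growth}
\lim_{n\to\infty}\frac1n\log Z^B(n\vec y)=\sum_ia_iy_i .
\end{equation}
Rescale the variables in \eqref{eq:Zf} by $n$, and put $s_k=\sum_iz_i^k$. The exponent, divided by $n$, converges uniformly on $GT(\vec y)$ to
\[
a_1s_\ell+\sum_{k<\ell}(a_{\ell-k+1}-a_{\ell-k})\,s_k .
\]
The coefficients of $s_1,\dots,s_{\ell-1}$ are non-negative, and $s_\ell$ is fixed. All the $s_k$ are maximal at $z^k=(y_{\ell-k+1},\dots,y_\ell)$, where the expression equals $\sum_ia_iy_i$. Laplace's method gives \eqref{eq:growth}.

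So $\vec a$ is a measurable function of a sample of $\mu_{\vec a}$, and $m$ is the law of this function under the mixture. The statement on extremal laws follows.\qed

\subsection{Proof of Corollary \ref{cor:multi}}
Mixtures of the $\nu_{\vec c}$ are stationary by Proposition \ref{prop:law}. Conversely, let the law of $f$ be multilayer stationary. By Remark \ref{rem:joint}, the joint law of the normalized functions $Z^{f_1,\dots,f_k}$ is a mixture of the laws of $(\Phi^{\vec a^k})_{k\le\ell}$, with $\vec a^k\in\overline{\mathbb W}_k$. We show that, almost everywhere for the mixing measure, $\vec a^k$ is obtained from $\vec a^{k+1}$ by deleting one entry. Then the $\vec a^k$ are the rearranged initial segments of one vector $\vec c$, and Proposition \ref{prop:law} and \eqref{eq:diag} finish the proof.

Extend $Z^{f_1,\dots,f_k}$ antisymmetrically to $\R^k$. By Lemma \ref{lem:V}(i), the functions $y\mapsto Z^{f_1,\dots,f_k}(y_1,\dots,y_{k-1},y)$ span $V_k=V(f_1,\dots,f_k)$. So $V_k$ is determined by the $k$-th function, and $V_k\subset V_{k+1}$.

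Let $\chi(g)=\limsup_{y\to+\infty}y^{-1}\log|g(y)|$. The \emph{exponents} of a finite-dimensional space $V$ of functions are the values of $\chi$ on $V\setminus\{0\}$. The multiplicity of $c$ is the dimension of $\{\chi\le c\}/\{\chi<c\}$, and it can only decrease when we pass to a subspace. It is therefore enough to show that $V(B_1,\dots,B_k)$ has exponents $\vec a$ when $B$ has drifts $\vec a\in\overline{\mathbb W}_k$.

Call these exponents $\chi_1\le\dots\le\chi_k$. The definition of $\psi_i$ gives $\chi(\psi_i)\le a_i$, so $\chi_i\le a_i$. On the other hand, expand the determinant of Lemma \ref{lem:V}(i) in a basis that realizes the exponents, at the point $n(1,\dots,k)$. By \eqref{eq:growth} and the rearrangement inequality, $\sum_iia_i\le\sum_ii\chi_i$. Hence $\chi_i=a_i$ for all $i$.\qed

\section*{Appendix: Inequalities for totally positive minors}
\addcontentsline{toc}{section}{Appendix: Inequalities for totally positive minors}

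We prove Lemma \ref{lem:TP}. All minors of the kernel $Z(x|y)$ are positive by (K1). Part (i) is Hadamard's inequality for totally positive matrices \cite[Chapter 1]{Pin}.

Consider a matrix with $\ell$ rows whose maximal minors are non-negative. Fix $\ell-2$ columns, and let $[pq]$ be the maximal minor that uses these columns and the columns $p,q$, all in their natural order. For $p<q<r<s$, the Pl\"ucker relation gives
\begin{equation}\label{eq:plucker}
[pr][qs]=[pq][rs]+[ps][qr]\ge[ps][qr].
\end{equation}

\emph{Part (ii).} The set $\W\times\W$ is stable under $\vee$ and $\wedge$. Suppose first that the two points differ in exactly two coordinates and are not comparable. If both coordinates belong to $\vec y$, the four values involved satisfy $y_i<y_i'<y_j<y_j'$ after relabelling, and the claim is \eqref{eq:plucker}. The case of two coordinates of $\vec x$ is the same. If one coordinate belongs to $\vec x$ and the other to $\vec y$, the Desnanot--Jacobi identity expresses the difference between the two sides as a product of a minor of size $\ell+1$ and a minor of size $\ell-1$. This product is positive.

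For general points $u,v\in\W\times\W$, go from $u\wedge v$ to $u$ through points $u^0,u^1,\dots$ by raising one coordinate at a time, in decreasing order of index. These points remain in $\W\times\W$. Define $v^0,v^1,\dots$ in the same way. The two sequences move disjoint sets of coordinates. So each elementary square of the grid $(u^\alpha\vee v^\beta)_{\alpha,\beta}$ falls under the case just treated. Multiplying the inequalities over all squares gives (ii).

\emph{Part (iii).} Form the matrix $Z(x_i|\cdot)$ with columns $y_1,\dots,y_\ell,y_\ell+1$, and add the column $(1,0,\dots,0)^T$ on the left. All maximal minors are positive. Apply \eqref{eq:plucker} with $p$ the added column and $(q,r,s)=(y_1,y_\ell,y_\ell+1)$. This gives
\[
\frac{Z_\ell(\vec x|y_1,\dots,y_{\ell-1},y_\ell+1)}{Z_\ell(\vec x|y_1,\dots,y_\ell)}\ge\frac{Z_{\ell-1}(x_2,\dots,x_\ell|y_2,\dots,y_{\ell-1},y_\ell+1)}{Z_{\ell-1}(x_2,\dots,x_\ell|y_2,\dots,y_\ell)} .
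\]
Induction on $\ell$ proves the first inequality. The second follows by reflection.\qed

\end{document}
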